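# On higher differentials for $\mathfrak{su}_N$ knot homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dunfield, Gukov and Rasmussen conjectured that the $\mathfrak{su}_N$ homology of a knot is the homology of its triply graded HOMFLY homology with respect to a differential of prescribed degree. Rasmussen built a spectral sequence between the two theories whose first differential has that degree.

We show that the conjecture is false for every $N\ge 2$, and that for every $N \ge 2$ the spectral sequence can run for arbitrarily many pages. For Khovanov homology, the 14-crossing pretzel knot $P(5,5,-4)$ is already a counterexample.

Finally, we show that the conjectured differential to knot Floer homology need not exist either. All the calculations are local, and are done by hand.

## 1 Introduction

Khovanov categorified the Jones polynomial in [Kh1], and the $\mathfrak{su}_3$ polynomial in [Kh2]. With Rozansky, he went on to construct a homology $H_N$ for every $\mathfrak{su}_N$ [KR1], and a triply graded homology $H$ for the HOMFLY polynomial [KR2]. Bar-Natan [BN] showed how to calculate the $\mathfrak{su}_2$ theory one subtangle at a time, and Morrison and Nieh [MN] did the same for $\mathfrak{su}_3$.

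The $\mathfrak{su}_N$ polynomials all come from the HOMFLY polynomial by setting $a=q^N$, and one would like to know what replaces this substitution for the homologies. Dunfield, Gukov and Rasmussen [DGR] proposed that $H(K)$ carries differentials $d_N$, each lowering the $a$-grading by a single step, with
$$H_N(K)\cong H\big(H(K),d_N\big),$$
and a similar differential $d_0$ computing knot Floer homology. Rasmussen [Ras] then constructed a spectral sequence from $H(K)$ to $H_N(K)$. Its $k$-th differential lowers the $a$-grading by $k$ steps, and we'll say it has *length* $k$. The conjectured isomorphism would follow if only length one ever occurred.

We'll prove three things.

- For every $N\ge2$, arbitrarily long differentials occur (Theorem 3.1). Their length grows linearly with the number of crossings.
- For every $N\ge 2$, there are knots for which *no* differential of the conjectured degree has homology $H_N(K)$ (Theorem 3.2). So a different choice of $d_N$ can't rescue the conjecture.
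- The conjecture also fails for knot Floer homology (Theorem 5.2).

We know of no earlier example of a higher differential for any $N\ge2$. Our method says nothing about $N=1$.

Here's the mechanism. Put many half twists on $N$ strands. At one end of the homological grading, the complex only involves the web in which all $N$ strands merge into a single edge. That edge carries $\Lambda^N$ of the standard representation, so in the $\mathfrak{su}_N$ theory it can be erased. In §3 we arrange two such twist regions, and a twisted band, so that erasing these edges lets the band untwist. The $\mathfrak{su}_N$ homology of the resulting knot vanishes in a long range of degrees.

The HOMFLY homology doesn't vanish there. In §4 we find that it is assembled from two pieces. One comes from the knot with an untwisted band, and occupies only $N+1$ different $a$-gradings. The other is a tail, contributed by the twists in the band, which drifts to higher and higher $a$-gradings. The two pieces have exactly the same size. In §5 we see that this forces the far end of the tail to cancel against classes at the near end.

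The appendix compares the argument with earlier work.

## 2 Preliminaries

### 2.1 Gradings, or, "What was conjectured?"

Homology is reduced, with rational coefficients, unless we say otherwise. We write degrees as monomials $t^hQ^iA^j$. Here $h$ is the homological degree, which differentials *lower*, and $Q=q^2$ and $A=a^2$ in the notation of [DGR]. Rasmussen's $\overline H{}^{\,i,j,k}$ has degree $t^{(j-k)/2}Q^{i/2}A^{j/2}$. The homology $H_N$ is graded by $t$ and $Q$ alone, and we compare it with $H$ by setting $A=Q^N$.

We write $\mathcal P(V)$ for the Poincaré series of $V$, and $V_h$ for its part in homological degree $h$. Inequalities between series are coefficientwise. The cone on $X\to Y$ has underlying object $tX\oplus Y$. Put
$$\nu_N=t^{-1}Q^NA^{-1}.$$

**Conjecture 2.1** (part of [DGR, Conjecture 3.1]). *Let $K$ be a knot.*

1. *For each $N\ge1$, there is a differential of degree $\nu_N$ on $H(K)$ whose homology, with $A=Q^N$, is $H_N(K)$.*
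2. *There is a differential of degree $t^{-3}A^{-1}$ on $H(K)$ whose homology is a regrading of $\widehat{HFK}(K)$.*

*Remark.* The conjecture in [DGR] postulates a finite dimensional triply graded theory without naming one. For large $N$ its differentials vanish for degree reasons, so by (2.2) below it would have the same Poincaré polynomial as $H(K)$. Our objections to Conjecture 2.1 only use Poincaré polynomials.

### 2.2 The foam theory

We calculate $H_M$ using webs and foams [QR, RW, ETW]. For $M=3$ this is the theory of [Kh2, MN]. We'll keep the letter $M$ for the rank of the theory in which we're calculating, and $N$ for the rank in which we want a counterexample.

Let $S$ be the oriented smoothing of a crossing, and $W_k$ the web in which $k$ strands merge into an edge labelled $k$ and split again. As in [MN], the positive crossing is the one whose differential is a zip. We normalize the positive and negative crossings as
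$$tQ^{1/2}S\xrightarrow{\ \text{zip}\ }W_2 \qquad\text{and}\qquad W_2\xrightarrow{\ \text{unzip}\ }t^{-1}Q^{-1/2}S. \tag{2.1}$$
The second and third Reidemeister moves then hold without shifts, and a positive curl contributes $tQ^{M/2}$. To match, we multiply the usual gradings on HOMFLY homology by $(tA^{1/2})^{\text{writhe}}$.

A dot on a strand has degree $Q$, and dots on the same component of a link are homotopic. The state space of a closed web has grading symmetric about zero. It is free over $\mathbb Q[x]/(x^M)$, where $x$ is the dot at the base point, and setting $x=0$ gives the reduced theory.

We need three more standard facts (see [QR, RW, Wed, Wu]). Write $e_l$ for the elementary symmetric polynomials, and $f_k$ for the complete symmetric polynomial of degree $M-k+1$ in $k$ variables.

**(F1)** Let $R=\mathbb Q[x_1,\dots,x_N]$. There is a graded monoidal functor from Soergel bimodules over $R$ to (the Karoubi envelope of) webs and foams. Up to grading shifts, it takes the Rouquier complex of a braid to its foam complex, and $B=R\otimes_{R^{S_N}}R$ to $W_N$. Multiplication by variables becomes dots.

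**(F2)** Let $k\le M$. As a module over the dots, the closure of $W_k$ has state space
$$\mathbb Q[x_1,\dots,x_k]\big/\big(f_1(x_1),\,f_2(x_1,x_2),\dots,f_k(x_1,\dots,x_k)\big).$$
For the closure of $W_kW_k$, adjoin $y_1,\dots,y_k$ with the relations $e_l(y)=e_l(x)$. Closing only the last strand of $W_k$ gives $W_{k-1}[z]/\big(f_k(x_1,\dots,x_{k-1},z)\big)$, where $z$ is the dot on the loop.

**(F3)** Suppose an edge labelled $N$ splits into $N$ strands, the last strand leaves, a new strand enters in its place, and the $N$ strands merge again. If $M=N$, this web is a direct sum of shifted copies of an edge labelled $N$ alongside an arc joining the two loose ends.

Fact (F3) expresses the triviality of $\Lambda^N\mathbb C^N$. Since everything depends on it, here's a proof using the Hom pairing, in the manner of [MN, §5.4]. Removing bigons, we may replace the $N-1$ middle strands by a single edge labelled $N-1$. The two webs to be compared are now equal in the spider. All four Hom spaces between them therefore have the graded dimension of $\mathbb Q[x]/(x^N)$, so each is free over this ring on one generator of degree zero. The pairing given by closing up foams is nondegenerate. Hence the generators going in opposite directions compose to nonzero scalars in both orders, and are isomorphisms.

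### 2.3 Rasmussen's spectral sequence

**Theorem 2.2** (Rasmussen [Ras, Theorem 2 and §5]). *Let $D$ be a connected closed braid diagram of a based link $L$. There is a triply graded module $C(D)$, finitely generated over the ring of dots on $D$, with the dot at the base point acting by zero. It carries a differential $d$ of degree $t^{-1}$, and for each $N\ge1$ an anticommuting differential $\partial_N$ of degree $\nu_N$, with the following properties.*

1. *The homology of $d$ is $H(L)$. Dots on the same component of $L$ act equally on it.*
2. *The homology of $d+\partial_N$ is $H_N(L)$, compatibly with the dots.*
3. *Filtering by $A$-degree gives a spectral sequence from $E_1=H(L)$ to $H_N(L)$. Its $k$-th differential has degree $t^{-1}Q^{Nk}A^{-k}$. When $L$ is a knot, the pages $E_k$, for $k\ge1$, are invariants of $L$.*

If $E_1$ is finite dimensional, as it is for a knot, there's no room for differentials once the rank is large. So
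$$\mathcal P(H_M)=\mathcal P(H)\big|_{A=Q^M}\qquad\text{for all large } M, \tag{2.2}$$
and these equations determine $\mathcal P(H)$.

We'll think of the spectral sequence as a matching. In each $\mathfrak{su}_N$ quantum degree, $(C(D),d+\partial_N)$ is a finite dimensional filtered complex over a field. It is therefore a direct sum of filtered complexes of dimension one or two. This gives a homogeneous basis of $H(K)$ consisting of *survivors*, which count $H_N(K)$, and *pairs*. Each pair is a source and a target joined by a differential of some length $k\ge1$. The number of pairs of length $k$ in each degree can be read off from $\mathcal P(E_k)-\mathcal P(E_{k+1})$, so it is a knot invariant.

### 2.4 Changing a crossing

The following is a filtered form of the skein sequence in [Ras, §7].

**Lemma 2.3.** *Suppose two knot diagrams differ in the sign of one crossing. They can be turned into closed braid diagrams $D_+$ and $D_-$, again differing at one crossing, without changing the writhes or the link given by the oriented smoothing $D_0$. There is a degree zero map $C(D_-)\to C(D_+)$, commuting with $d$ and $\partial_N$, whose cone is filtered homotopy equivalent to*
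$$Z=Q^{-1/2}\operatorname{Cone}\Big(Q\,C(D_0)\xrightarrow{\ x-x'\ }C(D_0)\Big).$$
*Here $x$ and $x'$ are the dots on the two arcs of the smoothing. The homology $H(Z)$ of $d$ on $Z$ is finite dimensional, so (2.2) applies to $Z$ too.*

*Proof.* Vogel's algorithm [Vog] braids a diagram using second Reidemeister moves away from the existing crossings.

Let $D_W$ have $W_2$ in place of the chosen crossing. By construction, $C(D_+)$ is the cone on the zip $C(D_0)\to C(D_W)$, and $C(D_-)$ is a shift of the cone on the unzip $C(D_W)\to C(D_0)$. Our map is the identity of $C(D_W)$. Cancelling this identity by Gaussian elimination leaves the cone on $\text{unzip}\circ\text{zip}=\pm(x-x')$. All the maps involved are homogeneous and commute with $\partial_N$. The grading shifts are fixed by (2.1), since they must agree with it for every $M$.

The dots $x$ and $x'$ lie on the two different components of $D_0$. By Theorem 2.2(1), the homology of $D_0$ is a finitely generated $\mathbb Q[x-x']$-module, so $H(Z)$ is finite dimensional. ∎

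## 3 The knots

### 3.1 A closed braid and a twisted band

Fix $N\ge2$ and $n\ge 3$, and let $\Delta$ be the positive half twist on $N$ strands. Choose positive permutation braids $\gamma$ and $\gamma'$ so that the permutation of $\beta=\Delta^n\gamma$ is an $N$-cycle, and that of $\beta'=\Delta^n\gamma'$ is the transposition of the last two strands.

Let $L$ be the closure of $\beta\beta'$, drawn with the $N$-th strand innermost. Join the two innermost arcs between the braids by a band across the middle, with $m$ positive full twists. Call the result $K_m$.

```
    ╔═════════════<═════════════╗
    ║   ┌──<──┐       ┌──<──┐   ║
  ┌─╨───┴─┐  ┌┴───────┴┐  ┌─┴───╨─┐
  │  β′   │  │ m full  │  │   β   │      ═══  N−1 strands
  │       │  │ twists  │  │       │      ───  one strand
  └─╥───┬─┘  └┬───────┬┘  └─┬───╥─┘
    ║   └──>──┘       └──>──┘   ║
    ╚═════════════>═════════════╝
```

Closing the last strand of $\beta$ leaves a tangle which permutes the other $N-1$ strands cyclically. Closing the last strand of $\beta'$ leaves one which doesn't permute them. Neither has a closed component, so $K_0$ is a knot. Hence every $K_m$ is a knot, and $L$ has two components.

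All crossings in the diagram are positive. If $N=2$ and $n$ is odd, $K_m$ is the pretzel knot $P(n,n,-2m)$, up to the convention for mirror images.

Our goal is to prove:

**Theorem 3.1.** *Let $2m\ge n$. For every integer $k$ with $N<k\le(n-1)/2$, the spectral sequence from $H(K_m)$ to $H_N(K_m)$ has a nonzero differential whose length is between $k-N$ and $k$.*

**Theorem 3.2.** *If $n$ is large enough, depending on $N$, and $2m\ge n$, then no differential of degree $\nu_N$ on $H(K_m)$ has homology $H_N(K_m)$.*

The diagram has at most $(n+1)N(N-1)+2m$ crossings. So for fixed $N$, and $m=\lceil n/2\rceil$, the lengths in Theorem 3.1 grow linearly with the number of crossings.

Both theorems rest on two lemmas. The first is special to $\mathfrak{su}_N$.

**Lemma 3.3.** *$H_N(K_m)_h=0$ for $h<\min(n,2m)$.*

For the second, apply Lemma 2.3 to a crossing in the band of $K_k$. Changing that crossing gives $K_{k-1}$, and smoothing it gives $L$ with $2k-1$ positive curls. Call the resulting cone $Z_k$. Put
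$$\Omega=\prod_{l=2}^N\frac{1+tAQ^{1-l}}{1-t^2Q^l}.$$

**Lemma 3.4.** *After multiplying all gradings by one common monomial in $Q$ and $A$, we have, modulo $t^{n-1}$,*
$$\mathcal P\big(H(K_0)\big)\equiv\Omega\cdot\frac{1+tAQ^{1-N}}{1-t^2Q^N}, \tag{3.1}$$
$$\mathcal P\big(H(Z_k)\big)\equiv\Omega\cdot(1+tQ)\cdot t^{2k-1}A^kQ^{-N}. \tag{3.2}$$
*Moreover, (3.1) with $A=Q^N$ gives $\mathcal P(H_N(K_0))$ modulo $t^{n-1}$.*

We'll prove Lemma 3.3 in §3.3, and Lemma 3.4 in §4.

### 3.2 Many half twists

Write $B=\mathbb Q[x_1,\dots,x_N,y_1,\dots,y_N]/(e_l(y)-e_l(x))$. Every Soergel bimodule is a $B$-module. For a permutation $\pi$, let $R_\pi$ be the quotient of $B$ by all the $y_{\pi(i)}-x_i$.

Choose homogeneous polynomials $a_{li}$ of degree $l-1$ with
$$e_l(y)-e_l(x)=\sum_i a_{li}\,(y_{\pi(i)}-x_i).$$
In particular, $a_{1i}=1$. Both $B$ and $R_\pi$ are complete intersections, so by Tate's theorem [Ta, Theorem 4] the dg algebra
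$$\Theta_\pi=B\otimes\Lambda[\theta_1,\dots,\theta_N]\otimes\mathbb Q[u_1,\dots,u_N],\qquad d\theta_i=y_{\pi(i)}-x_i,\quad du_l=\sum_ia_{li}\theta_i,$$
is a free resolution of $R_\pi$ over $B$. Here $\theta_i$ has degree $tQ$, and $u_l$ has degree $t^2Q^l$.

The Rouquier complex of the $i$-th positive crossing is $tQR\to B_i$, where $B_i=R\otimes_{R^{s_i}}R$. This map is injective, with cokernel $R_{s_i}$, and all three bimodules are free on each side. So the Rouquier complex of a positive braid with permutation $\pi$ is also a resolution of $R_\pi$.

**Lemma 3.5.** *Let $\gamma$ be any positive braid, and let $\pi$ be the permutation of $\Delta^n\gamma$.*

1. *The Rouquier complex of $\Delta^n\gamma$ is homotopy equivalent to a complex $F$ of Soergel bimodules in degrees $h\ge0$, in which $F_h$ is a sum of shifts of $B$ for $h<n$.*
2. *There is a chain map $\Theta_\pi\to F$ whose cone is homotopy equivalent to a complex of Soergel bimodules in degrees $h\ge n$.*

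*Proof.* Take the minimal complex of $\Delta$. For every $i$, some positive word for $\Delta$ begins with the $i$-th crossing, so the term in degree $0$ is a summand of a bimodule of the form $B_i\otimes X$. By Soergel's classification [Soe], its indecomposable summands are indexed by permutations having every $s_i$ as a left descent. Thus they're all shifts of $B$.

Let $F$ be the tensor product of $n$ copies of this complex with the complex of $\gamma$. Any summand in degree $h<n$ uses the degree $0$ term of at least one copy. Tensoring $B$ on either side with a Soergel bimodule gives a sum of shifts of $B$, which proves (1).

Since $\Theta_\pi$ is free, the identity of $R_\pi$ lifts to a map $\Theta_\pi\to F$. Its cone is exact, and is free over $B$ in degrees $h<n$. Starting in degree $0$, we can repeatedly split the surjection onto the lowest term and cancel it. This removes everything in degrees $h<n$. ∎

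By (F1), we may therefore replace $\Delta^n\gamma$ by $\Theta_\pi$ in any diagram whose other pieces lie in degrees $h\ge0$. Doing so doesn't change the homology in degrees $h\le n-2$.

### 3.3 Untwisting the band

*Proof of Lemma 3.3.* Work first in the unreduced $\mathfrak{su}_N$ theory. Use the complexes of Lemma 3.5(1) for $\beta$ and $\beta'$, and filter the complex of $K_m$ by the total homological degree $p$ coming from these two boxes. The band lies in degrees $h\ge0$, so the pieces with $p\ge n$ have no homology below degree $n$.

If $p<n$, each summand has $W_N$ in both boxes. Apply (F3) to the top half of the picture, and again to the bottom half. We obtain copies of a circle labelled $N$, whose state space is one dimensional, together with the band closed off by an arc at each end. The latter is an unknot with $2m$ positive curls. So this piece has homology only in degree $p+2m$.

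The unreduced complex is thus exact below degree $\min(n,2m)$. It is a bounded complex of free $\mathbb Q[x]/(x^N)$-modules, so it splits in those degrees, and stays exact there when we set $x=0$. ∎

## 4 Calculations

We now prove Lemma 3.4. We'll work in the $\mathfrak{su}_M$ theory for an arbitrary $M\ge N$, and obtain (3.1) and (3.2) with $A=Q^M$. Taking $M$ large and using (2.2) then gives the triply graded statements, while $M=N$ gives the last claim of the lemma.

One principle gets used repeatedly. Suppose a dg algebra is obtained from the Koszul complex of a regular sequence by freely adjoining further generators. Then replacing that Koszul complex by its homology is a quasi-isomorphism, as one sees by filtering by the degree in the further generators.

### 4.1 The untwisted knot

In the diagram of $K_0$, let $x=(x_1,\dots,x_{N-1})$ be the dots on the outer strands entering $\beta$, and $y=(y_1,\dots,y_{N-1})$ those on the outer strands leaving it. Let $z$ and $z'$ be the dots on the loops closing $\beta$ and $\beta'$. Put the base point at $x_1$.

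Replace both braids by their Tate resolutions. By (F2), the closed web which appears has state space $\mathbb Q[x,y,z,z']$ modulo
$$e_l(y)-e_l(x),\quad f_l(x_1,\dots,x_l)\quad(1\le l<N),\qquad f_N(x,z),\quad f_N(x,z'). \tag{4.1}$$
To reduce, we set $x_1=0$ and drop the relation $f_1=x_1^M$. This leaves $2N-1$ homogeneous relations in $2N-1$ variables. The quotient is finite dimensional, so they form a regular sequence.

Replace the state space by the Koszul complex of this sequence. Call its odd generators $\zeta_1,\dots,\zeta_{N-1}$ for the first family of relations, and $\eta_2,\dots,\eta_N,\eta_N'$ for the rest. Thus $\eta_l$ has degree $tQ^{M+1-l}$, and $\eta'_N$ has the same degree as $\eta_N$.

We have $e_l(y,z)-e_l(x,z)=d(\zeta_l+z\zeta_{l-1})$, where $\zeta_0=\zeta_N=0$. So the differentials of the two Tate resolutions lift to
$$du_l=\sum_ia_{li}\theta_i-\zeta_l-z\zeta_{l-1},\qquad du_l'=\sum_ia_{li}'\theta_i'+\zeta_l+z'\zeta_{l-1}.$$

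Each $d\theta_i$ or $d\theta'_i$ is the difference of the dots at the two ends of one passage through a box. Since $K_0$ is a knot, these $2N$ passages join the $2N$ dots in a single cycle. Omitting $\theta_1$, the other $2N-1$ of these differentials therefore form a basis for the linear forms.

By our principle, we may set those $2N-1$ odd generators, and all the dots, equal to zero. All that remains of the differential is
$$du_1=\theta_1-\zeta_1,\quad du_1'=\zeta_1,\qquad du_l=-\zeta_l,\quad du_l'=\zeta_l\quad(1<l<N).$$
The homology is therefore
$$\mathbb Q[u_2+u_2',\dots,u_{N-1}+u_{N-1}',\,u_N,\,u_N']\otimes\Lambda[\eta_2,\dots,\eta_N,\eta_N'].$$
Choose the common grading shift so that the unit has degree $t^0Q^0$. This shift has the form $Q^{b+cM}$, so it comes from a monomial in $Q$ and $A$. We obtain (3.1).

### 4.2 The link

Next we calculate the cone on the difference of dots on the two components of $L$. Apply Lemma 3.5 to the whole braid $\beta\beta'$. The reduced state space is $\mathbb Q[x_2,\dots,x_N]/(f_2,\dots,f_N)$, and we resolve it using odd generators $\eta_2,\dots,\eta_N$ as before. Now $y=x$, so the formula for $du_l$ needs no correction.

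The cone adds one more odd generator of degree $tQ$. After sliding the dots, its differential is $x_a-x_b$, with $a$ and $b$ on different components.

Regard the $\theta_i$ and this extra generator as edges joining the dots. They form two cycles connected by an edge. Set all the dots, and the edges of a spanning tree, equal to zero. One $\theta_i$ from each cycle remains, $du_1$ is their sum, and every other differential vanishes. The homology is
$$\Lambda[\theta]\otimes\mathbb Q[u_2,\dots,u_N]\otimes\Lambda[\eta_2,\dots,\eta_N],$$
with Poincaré series $\Omega\cdot(1+tQ)$ times the degree of the unit.

### 4.3 Lining up the gradings

To compare the two units, put $W_N$ in both boxes of both diagrams. Each state space is then a complete intersection with symmetric grading. So its unit lies in degree $Q^{-s/2}$, where $s$ is the sum of the degrees of the relations minus their number.

For $K_0$, (4.1) gives $s=(N-1)(M-1)+2(M-N)$. For $L$, (F2) gives $s=N(M-1)$. The unit in §4.2 has the same degree as the unit here, because both come from the generator of $R_\pi$. Thus the unit for $L$ lies $Q^{(M-2N+1)/2}$ above the unit for $K_0$.

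Including the shift in Lemma 2.3 and the $2k-1$ curls, the unit for $Z_k$ has degree
$$Q^{(M-2N+1)/2}\cdot Q^{-1/2}\cdot\big(tQ^{M/2}\big)^{2k-1}=t^{2k-1}Q^{kM-N}.$$
This gives (3.2), and completes the proof of Lemma 3.4. ∎

*Remark.* There's a good check on all of this. Setting $A=Q^N$ and summing the right side of (3.2) over $k\geq1$ gives exactly $t$ times the right side of (3.1). So the Euler characteristics cancel, as Lemma 3.3 says they must.

## 5 Long differentials

From now on we use the gradings of Lemma 3.4. Call
$$T=\bigoplus_{k=1}^m H(Z_k)$$
the *tail*. The long exact sequences from Lemma 2.3 give
$$\mathcal P\big(H(K_0)\big)-t^{-1}\mathcal P(T)\ \le\ \mathcal P\big(H(K_m)\big)\ \le\ \mathcal P\big(H(K_0)\big)+\mathcal P(T). \tag{5.1}$$
In homological degrees $h\le n-2$, the homology $H(K_0)$ lies in $A$-degrees $0\le j\le N$, and $T$ lies in $A$-degrees $j\ge1$.

### 5.1 A small example for $\mathfrak{su}_2$

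**Proposition 5.1.** *For $K=P(5,5,-4)$, no differential of degree $\nu_2$ on $H(K)$ computes reduced Khovanov homology. Rasmussen's spectral sequence has a nonzero differential of length two.*

*Proof.* Here $N=2$, $n=5$ and $m=2$. Modulo $t^4$,
$$\mathcal P\big(H(K_0)\big)\equiv(1+tAQ^{-1})^2(1+2t^2Q^2),$$
$$\mathcal P(T)\equiv tAQ^{-2}(1+tQ)(1+tAQ^{-1})(1+t^2Q^2)+t^3A^2Q^{-2}.$$
By (5.1), $H(K)$ is two dimensional in degree $t^2Q^2$. By Lemma 3.3, both classes must die.

They can't be sources, since there's nothing in negative $A$-degree. A differential of degree $\nu_2$ which hits them starts in degree $t^3A$, where $H(K)$ has dimension at most one. So one class is left over.

In the spectral sequence, that class must be hit by a longer differential. Nothing in homological degree $3$ has $A$-degree above $2$, so its length is two. ∎

*Remark.* For the positive knot, in the usual gradings of [DGR], the two classes lie in degree $a^{16}q^0t^{12}$. The only available partner for $d_2$ is in degree $a^{14}q^4t^{11}$.

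### 5.2 ... and how to adapt it to $\mathfrak{su}_N$

For $N\ge3$, the classes in $A$-degree $0$ have plenty of potential partners, so we look at the other end of $H(K_0)$ instead.

*Proof of Theorem 3.2.* Let $c=(N-1)+\sum_{l=2}^N(l-1)$, and for $s\ge0$ put
$$\mu=t^{N+2s}A^NQ^{Ns-c}.$$
Assume $2m\ge n\ge N+2s+3$, so that Lemma 3.4 covers all the degrees we'll look at.

A term of degree $\mu$ in (3.1) uses all $N$ odd generators and $s$ even ones. The $Q$-degree forces each even one to be $u_N$ or $u_N'$. So $H(K_0)$ has dimension $s+1$ in degree $\mu$.

It vanishes in degree $\mu\nu_N^{-1}$, whose $A$-degree is $N+1$. It also vanishes in degree $\mu\nu_N$. Indeed, a term there would omit one odd generator and still use $s$ even ones. Its $Q$-degree would then be at most $Ns-c+N-1$, which is one too small.

Now consider the tail in the three degrees $t\mu$, $\mu\nu_N$ and $\mu\nu_N^{-1}$. Only the $Z_k$ with $k\le N+1$ contribute, and there are boundedly many choices of odd generators. Once these are chosen, the remaining factor $\prod u_l^{b_l}$ has prescribed values of $\sum b_l$ and of $\sum(N-l)b_l$. The second of these values is independent of $s$. So in each of the three degrees, $T$ has dimension at most a constant $C$ depending only on $N$.

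By (5.1), $H(K_m)$ has dimension at least $s+1-C$ in degree $\mu$, and at most $C$ in each of the degrees $\mu\nu_N^{\pm1}$. Take $s=3C$. Then every differential of degree $\nu_N$ has nonzero homology in degree $\mu$. But $H_N(K_m)$ vanishes in homological degree $N+2s$, by Lemma 3.3. ∎

### 5.3 Arbitrarily many pages

To get long differentials, we have to rule out the tail cancelling against itself. For this we use the filtration as well as the gradings.

*Proof of Theorem 3.1.* Fix $h\le n-3$. Superscripts $\le N$ and $>N$ will restrict the $A$-degree. For each of our knots $K$, with braid diagram $D$, define
$$g(K)=\dim H_h\big(C(D)^{\le N},\,d+\partial_N\big).$$
In the matching of §2.3, $g(K)$ counts two kinds of basis elements of $H(K)_h^{\le N}$: the survivors, and the targets whose source has $A$-degree greater than $N$. In particular, it doesn't depend on $D$.

We start with $K_0$. It has no basis elements of $A$-degree greater than $N$ in homological degrees $h$ or $h+1$, so $g(K_0)=\dim H_N(K_0)_h$. Set $Q=A=1$ in Lemma 3.4, and sum (3.2) over $1\le k\le m$. Since $2m\ge n$, we find
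$$g(K_0)=\dim T_{h+1}.$$

Next we add the twists one at a time. Restricting Lemma 2.3 to $A$-degrees at most $N$ gives a long exact sequence, from which
$$g(K_k)\ \ge\ g(K_{k-1})-\dim H_{h+1}\big(Z_k^{\le N},\,d+\partial_N\big)\ \ge\ g(K_{k-1})-\dim H(Z_k)_{h+1}^{\le N}.$$
Adding these inequalities,
$$g(K_m)\ \ge\ \dim T_{h+1}-\dim T_{h+1}^{\le N}\ =\ \dim T_{h+1}^{>N}. \tag{5.2}$$

On the other hand, $K_m$ has no survivors in degree $h$, by Lemma 3.3. So $g(K_m)$ is the number of basis elements of $H(K_m)_{h+1}^{>N}$ which are sources with target in $A$-degree at most $N$. Together with (5.1), this gives
$$g(K_m)\ \le\ \dim H(K_m)_{h+1}^{>N}\ \le\ \dim T_{h+1}^{>N}. \tag{5.3}$$

Comparing (5.2) and (5.3), we have equality throughout. Thus, in homological degrees at most $n-2$:

1. $H(K_m)$ and $T$ have the same graded dimension in $A$-degrees greater than $N$.
2. *Every* basis element of $H(K_m)$ in those $A$-degrees is a source, and its target has $A$-degree between $0$ and $N$.

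If $N<k\le(n-1)/2$, then (1) and (3.2) provide a basis element of degree $t^{2k-1}A^kQ^{-N}$. By (2), it is the source of a differential whose length is between $k-N$ and $k$. ∎

### 5.4 Knot Floer homology

**Theorem 5.2.** *Let $K=P(n,n,-2m)$, with $n\ge13$ odd and $2m>n$. Every differential of degree $t^{-3}A^{-1}$ on $H(K)$ has homology of dimension greater than $\dim\widehat{HFK}(K)$.*

*Proof.* Since $2m>n$, the knot is quasi-alternating [CK], so $\dim\widehat{HFK}(K)=\det K$ by [MO].

Call the degree $t^hQ^iA^j$ even or odd according to the parity of $h+i$. The Euler characteristic of $H(K)$ for this parity is, up to sign, the value of the Alexander polynomial at $-1$, so it is $\pm\det K$. The differential is odd. It therefore suffices to show that its homology contains classes of both parities.

Use Lemma 3.4 with $N=2$. As in §5.1, $H(K)$ is two dimensional in the even degree $t^2Q^2$, and the differential vanishes there. By (5.1), the dimension in degree $t^5Q^2A$ is at most one. So an even class survives.

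In homological degrees at most $n-2$, the whole tail is odd. Hence so is the part of $H(K)$ in $A$-degrees greater than $2$. By statement (1) in §5.3, there is a class in degree $t^7A^4Q^{-2}$. Its possible partners lie in degrees $t^4A^3Q^{-2}$ and $t^{10}A^5Q^{-2}$. These are even, so $H(K)$ vanishes there, and an odd class survives too. ∎

## A How this fits with earlier work

Several of the ingredients are borrowed. The complex $\Theta_\pi$ is Abel and Hogancamp's model of the categorified antisymmetrizer [AH]. Lemma 3.5 is a quantitative form of their theorem that powers of the full twist converge to it, and §4.2 is a calculation of the kind they carry out. On two strands one recovers the periodic complex which Morrison and Nieh found for $\mathfrak{su}_3$ [MN, §6.1].

The use of long twist regions to kill turnbacks goes back to Rozansky [Roz], and Krasner [Kra] calculated the $\mathfrak{su}_N$ complex of a twisted band. Lewark [Lew] combined pretzel knots, skein sequences and Rasmussen's spectral sequence to study concordance invariants. Manion [Man] calculated the Khovanov homology of three-strand pretzel knots. What we've added is the configuration of §3.1, together with the comparison between the untwisted knot and the tail in §5.

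Our counterexamples leave the proved parts of the Dunfield–Gukov–Rasmussen picture intact. The symmetry of HOMFLY homology holds [GHM]. Beliakova, Putyra, Robert and Wagner [BPRW] relate it to knot Floer homology by spectral sequences, and Theorem 5.2 shows that these can't be replaced by one differential of the predicted degree. Likewise, Theorem 3.1 shows that Rasmussen's spectral sequence can't be cut off at any fixed page.

Chandler and Gorsky [CG] examined knots with up to 11 crossings, whereas our smallest diagram has 14. Ballinger, Gorsky, Hogancamp and Wang [BGHW] proved collapse for the $y$-ified stable homology of torus knots. Our knots are built from the same long twist regions, but the long differentials come from the antiparallel band.
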